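# Designs in sparse hypergraphs and transference at the optimal density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, under a mild codegree condition, a $q$-uniform hypergraph contains an $(n,q,r)$-Steiner system unless it is close to having a space or a divisibility obstruction. The hypergraph need not be random, and its degrees may be logarithmic in $n$. We deduce that for all $r\le d<q$ the minimum $d$-degree threshold for Steiner systems transfers to the random $q$-uniform hypergraph once $p\ge C\log n/n^{q-d}$, which is optimal up to $C$. The proof uses an absorber that is not contained in the host, and removes it by a differential inequality for influences.

## 1 Introduction

Dirac's theorem says that minimum degree $n/2$ forces a Hamilton cycle. Answering a question of Sudakov and Vu [24], Lee and Sudakov [20] showed that it survives in random graphs. If $p\gg\log n/n$, then with high probability (w.h.p.) every spanning subgraph of $G(n,p)$ with minimum degree at least $(1/2+o(1))np$ is Hamiltonian. One would like such *transference* theorems for hypergraphs, at every density at which they make sense.

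Let $\mathcal H^q(n,p)$ be the binomial random $q$-graph. Ferber and Kwan [10] transferred the minimum degree thresholds for perfect matchings when $p\ge\max\{n^{-q/2+o(1)},Cn^{2-q}\}$. Petrova and Trujić [22] treated loose Hamilton cycles in $3$-graphs, needing $p\ge Cn^{-3/2}\log n$ for vertex degrees. Alvarado, Kohayakawa, Lang, Mota and Stagni [2] reached $n^{-(q-1)/2+o(1)}$ for general $q$. For vertex degrees the natural density is $\log n/n^{q-1}$. The gap has a common cause: these proofs find absorbers of bounded size in the host, and at the natural density such absorbers are not available.

We address this obstacle for designs. Fix $q>r\ge1$. Call the $q$-subsets of $[n]$ *blocks* and the $r$-subsets *cells*, and let $\mathcal V$ be the set of cells. An $(n,q,r)$-*Steiner system* is a set of blocks covering each cell exactly once; for $r=1$ it is a perfect matching. We call $n$ *admissible* if $\binom{q-i}{r-i}$ divides $\binom{n-i}{r-i}$ for all $i<r$. Keevash [16] proved that Steiner systems exist for all large admissible $n$; see also [8, 11].

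The threshold for their appearance in $\mathcal H^q(n,p)$ was found for $r=1$ in [14] and for triple systems in [13, 17], following [15, 23]. For $r=2$, Delcourt, Kelly and Postle [5] obtained the upper bound $n^{-(q-6)/2}$, again losing half of the exponent to absorbers. Tran [25] recently transferred fractional clique decompositions to random hypergraphs.

Our main result is deterministic. Write $D_j=\binom{n-j}{q-j}$, and let $\|x\|$ be the distance from $x$ to the nearest integer. For a function $\theta$ on cells and a set of points $U$, put $\theta(U)=\sum_{v\subseteq U}\theta_v$.

**Theorem 1.1.** *For all $q>r\ge1$ and $K\ge1$ there is $c>0$ such that the following holds for all large admissible $n$, with $\lambda=c/\log n$. Let $G$ be a $q$-graph on $[n]$ and $D>0$, and suppose:*

**(A1)** *Every cell lies in at most $D$ blocks of $G$, and every $(r+1)$-set in at most $\lambda D$. For distinct cells $v,w$ there are at most $(\lambda D)^2$ triples $(e,u,e')$ with $e,e'\in G$, $u\in\mathcal V\setminus\{v,w\}$, $u\cup v\subseteq e$ and $u\cup w\subseteq e'$.*

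**(A2)** *For every $b:\mathcal V\to[1-1/K,1+1/K]$ there are weights $0\le x_e\le K/D$ on $G$ with $\sum_{e\supseteq v}x_e=b_v$ for all cells $v$.*

**(A3)** *For every $\theta:\mathcal V\to\mathbb R/\mathbb Z$,*
$$\frac1D\sum_{e\in G}\|\theta(e)\|^2\ \ge\ \frac1{KD_r}\sum_{e\in\binom{[n]}q}\|\theta(e)\|^2 .$$

*Then $G$ contains an $(n,q,r)$-Steiner system.*

Condition (A2) says that $G$ robustly has a fractional solution. Condition (A3) says that its blocks robustly generate the same lattice as all blocks do. These exclude the space and divisibility barriers known from dense hypergraphs [16, 18]. The last part of (A1) is automatic if $(r+1)$-degrees are at most $\lambda^2D/\binom qr$. Earlier Fourier-analytic existence theorems concern designs of large index [19] and transversals in quasirandom Latin squares [9]. Here the index is one and $D$ may be of order $\log n$.

For an example with $r=1$, let $G$ be a Steiner triple system of order divisible by three, and $D=(n-1)/2$. Then (A1) holds, and the weights $x_e=(b(e)-\sum_vb_v/D)/(D-1)$ give (A2) with $K=6$. So, for each fixed $K\ge6$, every large such system without a parallel class violates (A3).

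For $r\le d<q$, let $\delta_d(G)$ be the minimum number of blocks of $G$ containing a $d$-set. Let $\delta_d=\delta_d(q,r)$ be the least number such that, for every $\gamma>0$ and all large admissible $n$, the condition $\delta_d(G)\ge(\delta_d+\gamma)D_d$ forces a Steiner system.

**Theorem 1.2.** *Let $1\le r\le d<q$. For every $\gamma>0$ there is $C>0$ such that the following holds if $n$ is admissible and $p\ge C\log n/n^{q-d}$. W.h.p. every spanning subgraph $G\subseteq\mathcal H^q(n,p)$ with $\delta_d(G)\ge(\delta_d+\gamma)pD_d$ contains an $(n,q,r)$-Steiner system.*

The constant $\delta_d$ is optimal, as one sees by intersecting dense extremal examples with $\mathcal H^q(n,p)$. The density is optimal too, since for small $C$ some $d$-set w.h.p. has degree zero. We do not determine $\delta_d$. For Steiner triple systems it equals $3/4$, by Lee [21] and Delcourt, Lesgourgues and Postle [6]. The case $r=1$ is the statement conjectured in [10], in the above range of $p$. As $\delta_r<1$, the case $G=\mathcal H^q(n,p)$ gives the threshold predicted in [15].

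To prove Theorem 1.1 we add to $G$ a few auxiliary blocks, forming a refined absorber of Delcourt and Postle [8]. With their help, a random divisible set of cells of density $1/4$ can be decomposed. We then delete the auxiliary blocks at random while raising the density. Deletion costs a small multiple of a total influence, and raising the density gains a constant multiple of it (Section 5). Trading one parameter against another in this way goes back to Aizenman and Grimmett [1]. At density $1/2$, both the random set and its complement are decomposable in $G$.

The gain needs two tools. Section 3 replaces the divisibility conditioning by a product space. Section 4 extends (A3) from characters to all Boolean functions, building on correlation rounding [3] and the product-state approximations of Brandão and Harrow [4]. Section 6 prepares the verification of (A2) and (A3) in random hypergraphs, and Section 7 proves both theorems.

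## 2 Preliminaries

Put $k=\binom qr$ and $N=|\mathcal V|$. We identify an $r$-graph with its indicator vector in $\mathbb Z^{\mathcal V}$, and write $\partial U=\binom Ur$. Blocks *decompose* an $r$-graph if their sets $\partial e$ partition it. We write $G[V]=\{e\in G:\partial e\subseteq V\}$. Unrestricted sums over $e$ range over all blocks.

Let $\Delta(T)$ be the maximum $(r-1)$-degree of an $r$-graph $T$. If one point of a random cell is, given the others, uniform on at least $n/2$ points, then the cell lies in $T$ with probability at most $2\Delta(T)/n$.

Until the end of Section 5, $G$ satisfies (A1)–(A3) and
$$1/n\ll c\ll\varepsilon\ll\beta\ll 1/K,\,1/q .$$
Constants in $\lesssim$, $O$ and $\Omega$ depend only on $q$ and $K$. We put $\xi=n^{-10q}$, and *negligible* means $n^{-\omega(1)}$. By (A2), every cell has degree at least $D/K$. By the separation theorem, (A2) is equivalent to
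$$\sum_v\varphi_v+\frac1K\sum_v|\varphi_v|\le\frac KD\sum_{e\in G}\varphi(e)_+\qquad\text{for all }\varphi\in\mathbb R^{\mathcal V}. \tag{1}$$

### 2.1 Divisibility

Call $z\in\mathbb Z^{\mathcal V}$ *$m$-divisible* if $\binom{m-|I|}{r-|I|}$ divides $\sum_{v\supseteq I}z_v$ whenever $|I|<r$. Let $\Lambda$ be the lattice of $q$-divisible vectors, $Q=\mathbb Z^{\mathcal V}/\Lambda$, and $M=\prod_{i<r}\binom{q-i}{r-i}$. Then $MQ=0$.

**Theorem 2.1** ([12, 26]). *If $m>r$ and $|U|\ge m+r$, then every $m$-divisible vector supported on $\partial U$ is an integer combination of the $\partial U'$ with $U'\in\binom Um$.*

**Lemma 2.2.** *Let $W$ be a set of $q+r$ points.*

*(i) There is a map $\rho:\mathbb Z^{\mathcal V}\to\mathbb Z^{\mathcal V}$ such that $\rho(z)\in z+\Lambda$ depends only on $z+\Lambda$, and $\rho(z+1_v)-\rho(z)$ is supported on $\partial(v\cup W)$.*

*(ii) For every $\theta:\mathcal V\to\mathbb R/\mathbb Z$ there is $\theta':\mathcal V\to\mathbb R$ with $\theta'(e)\equiv\theta(e)$ for all blocks $e$, and $|\theta'_v|\lesssim\sum_{e\subseteq v\cup W}\|\theta(e)\|$.*

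*Proof.* For $I\subseteq[n]\setminus W$ with $|I|\le r$, the *$I$-part* of $z$ is its restriction to the cells $v$ with $v\setminus W=I$. The $I$-parts of the $\partial e$ with $I\subseteq e\subseteq I\cup W$ generate a lattice $\Lambda_I$. By Theorem 2.1 with parameters $q-|I|$ and $r-|I|$, it consists of all divisible vectors of the link, so it has full rank. Lift a basis of $\Lambda_I$ to combinations of these $\partial e$, in a way depending only on $|I|$. A lift has zero $I'$-part unless $I'\subseteq I$.

If $z\in\Lambda$ and $I$ is a largest set with non-zero $I$-part, then this part is divisible in the link, so lies in $\Lambda_I$. In particular, the lifts generate $\Lambda$.

For (i), fix coset representatives for each $\Lambda_I$. Go through the sets $I$ by decreasing size, subtracting lifts to make the $I$-part a representative. By the previous paragraph, each coset of $\Lambda$ contains only one reduced vector. Reducing $\rho(z)+1_v$ involves only sets $I\subseteq v$.

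For (ii), go through the sets $I$ by increasing size. Choose the $I$-part of $\theta'$ so that, for each lift $z$ at $I$, $\langle\theta',z\rangle$ is the representative of $\langle\theta,z\rangle$ in $(-1/2,1/2]$. This is an invertible linear system of bounded size, and the bound follows by induction. ∎

### 2.2 Absorbers and the nibble

**Theorem 2.3** ([11]; see also [8]). *For every $q$-divisible $r$-graph $T$ there is an $r$-graph $A$, with no cell inside the point set of $T$, such that both $A$ and $A\cup T$ have decompositions into blocks.*

**Theorem 2.4** (Refined Omni-Absorber Theorem [8]). *There are $C_0,\varepsilon_1>0$, depending only on $q,r$, with the following property. Let $T\subseteq\mathcal V$ have minimum $(r-1)$-degree at least $(1-\varepsilon_1)n$, and let $X\subseteq T$ have $\Delta(X)\le n/C_0$. Then there are $A\subseteq T\setminus X$ with $\Delta(A)\le C_0\max\{\Delta(X),n^{1-1/r}\log n\}$, and a family $\mathcal F$ of blocks with all cells in $X\cup A$, such that:*

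- *each cell lies in at most $C_0$ members of $\mathcal F$;*
- *for every $q$-divisible $X^\circ\subseteq X$, some subfamily of $\mathcal F$ decomposes $X^\circ\cup A$.*

**Theorem 2.5** (Nibble with reserves [7], as stated in [8]). *For $k\ge2$ and $a\in(0,1)$ there is $a'>0$ such that the following holds for large $D'$. Let $J_1,J_2$ be edge-disjoint $k$-uniform multi-hypergraphs with $V(J_1)\cap V(J_2)=Z$, whose union has codegrees at most $D'^{1-a}$. Suppose that:*

- *all degrees in $J_1$ are at most $D'$, and those in $Z$ are at least $(1-D'^{-a})D'$;*
- *each edge of $J_2$ meets $Z$ exactly once, and degrees in $J_2$ are at least $D'^{1-a'}$ in $Z$ and at most $D'$ outside $Z$.*

*Then $J_1\cup J_2$ has a matching covering $Z$.*

### 2.3 Concentration

**Lemma 2.6.** *Let $T\subseteq\mathcal V$, and let $\pi$ be a uniformly random permutation of $[n]$. With probability at least $1-\xi^2$, every cell lies in at most $(2k\Delta(T)/n+\varepsilon)D$ blocks of $G$ that have another cell in $\pi(T)$.*

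*Proof.* Fix a cell $v$ and condition on $\pi^{-1}$ on $v$. The expected count is at most $2k\Delta(T)D/n$. Expose the other values $\pi^{-1}(x)$ in decreasing order of $c_x=\deg_G(v\cup\{x\})$. A transposition coupling bounds the martingale differences by $2c_x$. Since $\sum c_x^2\le q\lambda D^2$, Azuma's inequality and a union bound finish the proof. ∎

The next lemma is a case of McDiarmid's inequality.

**Lemma 2.7.** *Let $(Z_v)_{v\in\mathcal V}$ be independent. Let $T$ be an independent random set of at most $a$ cells, containing any given cell with probability at most $a\lambda$. Let $g_T\in[0,1]$ be a function of $(Z_v)_{v\in T}$. Then $Y=\mathbb E_Tg_T$ satisfies $\Pr[|Y-\mathbb EY|>t]\le2\exp(-2t^2/(a^2\lambda))$.*

This is at most $\xi^3$ when $c$ is small in terms of $a$ and $t$.

## 3 Divisible random hypergraphs

Fix $S\subseteq\mathcal V$ with $\Delta(S)\le\beta n$, a vector $z_0\in\mathbb Z^{\mathcal V}$, and $\alpha\in[1/4,1/2]$. Put
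$$V=\mathcal V\setminus S,\qquad\mathcal Z=\{Z\subseteq V:Z+z_0\in\Lambda\}.$$
Let $\mu$ be the product measure of density $\alpha$ on subsets of $\mathcal V$. Let $\nu$ be the law of $Z\cap V$ under $\mu$, conditioned to lie in $\mathcal Z$.

For complex $\psi\in L^2(\mu)$ and $T\subseteq\mathcal V$, define
$$\nabla_T\psi(Z)=\psi(Z\cup T)-\psi(Z\setminus T),\qquad\operatorname{Inf}_T(\psi)=\|\nabla_T\psi\|_2^2,\qquad I(\psi)=\sum_v\operatorname{Inf}_v(\psi).$$
We abbreviate $\operatorname{Inf}_{\partial e}$ to $\operatorname{Inf}_e$. Changing one coordinate at a time shows that, for $T'\subseteq T$ and $|T|=O(1)$,
$$\|\nabla_T\psi-\nabla_{T'}\psi\|_2^2\lesssim\sum_{v\in T\setminus T'}\operatorname{Inf}_v(\psi). \tag{2}$$

### 3.1 Gadgets

Let $L=\lceil\log^2n\rceil$. Choose a uniformly random $(q+r)$-set $W$. Choose a set $\Gamma$ of *labels* by taking each cell independently with probability $n^{-1/(2k)}$. Each cell $w$ lies in $\Omega(n)$ blocks that pairwise intersect only in $w$. So, except with negligible probability, $\Delta(\Gamma)\le2n^{1-1/(2k)}$ and every $w$ has a block $e_w\supseteq w$ with $\partial e_w-w\subseteq\Gamma$. Choose $e_w$ uniformly among these.

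For each $u\in\Gamma$, sample $L$ independent uniform blocks $e\supseteq u$, and call the sets $\partial e-u$ *gadgets with label $u$*. Let $B$ be the union of all gadgets. We call these data the *scheme*. Its law is invariant under permutations of $[n]$.

An $(r-1)$-set meets $O(\Delta(\Gamma)n^{r-1-i})$ labels in exactly $i$ points. A block sampled for such a label contains it with probability $O(n^{i-r+1})$. By Chernoff's inequality, $\Delta(B)=O(Ln^{1-1/(2k)})=o(n)$ except with negligible probability.

Go through the gadgets in order, and *keep* those that avoid $S$ and all earlier gadgets. While the earlier ones have degree $o(n)$, the next is kept with probability at least $3/4$. So, except with negligible probability, every label keeps at least $L/2$ gadgets. The scheme is *successful* if all these properties hold.

All gadgets with label $u$ have the same class $g_u=[-1_u]\in Q$, and $[1_w]=\sum_{u\in\partial e_w-w}g_u$. Hence the $g_u$ generate $Q$.

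**Lemma 3.1.** *The set $\mathcal Z$ is non-empty. For $T\subseteq V$ with $|T|\le L/4$, the marginals of $\nu$ and $\mu$ on $T$ are at negligible total variation distance.*

*Proof.* Fix a successful scheme and an event $\mathcal E$ depending on $T$. Expand the indicator of $\mathcal Z$ in characters $\chi$ of $Q$. Each label has at least $L/4$ kept gadgets avoiding $T$. If $\chi(g_u)\ne1$, each such gadget with label $u$ contributes an independent factor of modulus $1-\Omega(1)$. A character is determined by the $M$-th roots of unity $\chi(g_u)$. Therefore
$$\sum_{\chi\ne1}\big|\mathbb E_\mu1_{\mathcal E}\,\chi(Z\cap V)\big|\le\mu(\mathcal E)\big((1+Me^{-\Omega(L)})^{|\Gamma|}-1\big).$$
So $\mu(\mathcal E,\ Z\cap V\in\mathcal Z)=\mu(\mathcal E)/|Q|$, up to a negligible relative error. ∎

**Lemma 3.2.** *In Lemma 2.7, suppose $T\subseteq V$ and $c$ is small in terms of $a,t$. Then $\nu(|Y-\mathbb E_\mu Y|>t)\le\xi^3$.*

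*Proof.* Let $\ell=2\lceil20q\log n\rceil$. The function $(Y-\mathbb E_\mu Y)^\ell$ is an average of functions bounded by one, each depending on $O(a\log n)$ cells. By Lemmas 3.1 and 2.7, its $\nu$-mean is at most $(t/3)^\ell+2\exp(-2t^2/(9a^2\lambda))+n^{-\omega(1)}$. Apply Markov's inequality. ∎

### 3.2 Passing to a product space

Changing a single cell destroys divisibility. The next lemma repairs this so cheaply that influences of cells are controlled by influences of blocks.

**Lemma 3.3** (Extension Lemma). *There is a random map $\Phi:\{0,1\}^{\mathcal V}\to\mathcal Z$, coupled with the scheme and undefined only with negligible probability, with the following properties.*

**(E1)** *$\Phi(Z)$ depends only on $Z\cap(V\setminus B)$, and agrees with $Z$ on $V\setminus B$.*

**(E2)** *If $Z'-Z\in\Lambda$ is supported on $V\setminus B$, then $\Phi(Z')-\Phi(Z)=Z'-Z$.*

**(E3)** *For an independent $Z\sim\mu$, the joint law of the scheme and $\Phi(Z)$ is at negligible total variation distance from that of the scheme and an independent sample of $\nu$.*

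*Given $f:\mathcal Z\to\{0,1\}$, put $h=f\circ\Phi$, with $h=0$ if $\Phi$ is undefined. Then:*

**(E4)** *If $y\subseteq V$ lies in $\Lambda$ and $|y|=O(1)$, then $\nu(Z\cap y=\varnothing,\ f(Z\cup y)\ne f(Z))\lesssim\mathbb E\operatorname{Inf}_y(h)+\xi^3$.*

**(E5)** *$\mathbb EI(h)\lesssim D_r^{-1}\sum_e\mathbb E\operatorname{Inf}_e(h)+\xi$.*

*Proof.* We leave $\Phi$ undefined unless the scheme is successful. A kept gadget is *full* in a set containing it and *empty* in a set avoiding it. Apply Lemma 3.1 to $\lfloor L/(4k)\rfloor$ kept gadgets of one label at a time. This gives $c_1=\Omega(1)$ such that, under both $\mu$ and $\nu$ and except with negligible probability,
$$\text{every label has at least }c_1L\text{ full and }c_1L\text{ empty kept gadgets.} \tag{3}$$

*Construction.* Sample $Z^*\sim\mu$, and call a kept gadget *pure* if it is full or empty in $Z^*$. Let $a_u$ be the number of pure gadgets with label $u$. Leave $\Phi$ undefined if some $a_u<c_1L$. Order the pure gadgets of each label uniformly at random.

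Given which gadgets are pure, the number of full ones has law $\operatorname{Bin}(a_u,p_0)$ under $\mu$, where $p_0=\alpha^{k-1}/(\alpha^{k-1}+(1-\alpha)^{k-1})$. For $j\in\mathbb Z_M$, let $X_u^{(j)}$ have this law conditioned on being $j$ modulo $M$. Couple these $M$ variables by their quantiles, independently for different $u$. Binomial probabilities are log-concave, so $X_u^{(j+1)}-1$ is stochastically dominated by $X_u^{(j)}$. Thus $X_u^{(j+1)}\le X_u^{(j)}+1$ for all $j$, and any two of the variables differ by less than $M$.

With $\rho$ from Lemma 2.2, define
$$t(z)=\sum_w\rho(z)_w(\partial e_w-w)\in\mathbb Z_M^\Gamma .$$
It depends only on $[z]$, and $\sum_ut(z)_ug_u=[z]$. Changing $z_v$ by one changes $t(z)$ only on the bounded set $\Gamma_v=\bigcup_{w\in\partial(v\cup W)}(\partial e_w-w)$. Choose $\kappa$ uniformly from the kernel of the map $j\mapsto\sum j_ug_u$ on $\mathbb Z_M^\Gamma$.

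Given $Z$, let $Z_1\subseteq V$ agree with $Z$ on $V\setminus B$, avoid the pure gadgets, and agree with $Z^*$ on the rest of $V$. Put $j=t(-z_0-Z_1)+\kappa$. Let $\Phi(Z)$ consist of $Z_1$ and the first $X_u^{(j_u)}$ pure gadgets of each label $u$. Then $\Phi(Z)\in\mathcal Z$, and (E1) and (E2) hold.

*Proof of (E3) and (E4).* Under $\mu$, condition on the set of pure gadgets and on all cells outside them, with all $a_u\ge c_1L$. The vector of residues of the numbers of full gadgets is then uniform on $\mathbb Z_M^\Gamma$, up to a negligible relative error. Membership of $\mathcal Z$ restricts this vector to a coset of the kernel. All cosets have equal size, so this restriction has negligible effect on the conditioned data and makes the residues almost uniform on the coset. Together with (3), this gives (E3).

By invariance, $y$ avoids $B$ with probability $1-o(1)$. So (E4) follows from (E1)–(E3).

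*Proof of (E5).* A *move* is a vector $y\in\Lambda$ with entries in $\{0,\pm1\}$. Put
$$J_y=\nu(Z+y\in\mathcal Z,\ f(Z+y)\ne f(Z)),$$
and let $\bar J_y$ be its average over the images of $y$ under permutations of $[n]$.

For $v\in V\setminus B$, the move $\Phi(Z\cup v)-\Phi(Z\setminus v)$ is $1_v$ plus a signed sum of $i=O(1)$ gadgets with labels in $\Gamma_v$. Condition on $\Phi(Z\setminus v)$ and on all random choices except the orders. For each label, the changed gadgets form a uniform subset of the full ones or of the empty ones. Under (3), a given move with $i$ gadgets therefore has probability $O(L^{-i})$. Let $\mathcal Y_{v,i}$ be the set of moves that can be formed in this way from any $i$ gadgets with labels in $\Gamma_v$, kept or not. It has size $O(L^i)$. By (E3),
$$\mathbb EI(h)\lesssim\mathbb E\sum_v\sum_{i=O(1)}L^{-i}\sum_{y\in\mathcal Y_{v,i}}J_y+\xi^2 .$$
The measure on moves appearing here is permutation-invariant and has mass $O(N)$. Hence $\mathbb EI(h)\lesssim N\max_y\bar J_y+\xi^2$, where the maximum is over moves of bounded size.

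Write such a move as $y^+-y^-$. Extend each cell of $y^+$ to a block using new points, and let $Y$ be the set of new cells. Then $y^-\cup Y$ is $q$-divisible. Let $A$ be given by Theorem 2.3 for it, with its additional points also new. If $Z,Z+y\in\mathcal Z$ and $Y\cup A\subseteq V\setminus Z$, we can pass from $Z$ to $Z+y$ inside $\mathcal Z$ in three stages:

1. add the extending blocks;
2. add the blocks of a decomposition of $A$;
3. remove the blocks of a decomposition of $A\cup Y\cup y^-$.

Let $e_1,e_2,\dots$ be the boundedly many blocks used.

Embed the new points uniformly at random. Each cell of $Y\cup A$ contains one of them, so $Y\cup A\subseteq V$ with probability at least $1/2$. By Lemma 3.2, for all $Z$ outside a set of $\nu$-measure $\xi^3$, a proportion $\Omega(1)$ of the embeddings has $Y\cup A\subseteq V\setminus Z$. Each step changes $\nu$ by a bounded factor, so $J_y\lesssim\mathbb E\sum_iJ_{\partial e_i}+\xi^3$. Averaging over images of $y$ makes each $e_i$ uniform. Finally, $N\bar J_{\partial e}=kD_r^{-1}\sum_eJ_{\partial e}$, and (E4) gives (E5). ∎

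## 4 Comparison Lemma

For $\psi(Z)=\exp(2\pi\mathrm i\sum_{v\in Z}\theta_v)$, the influence $\operatorname{Inf}_e(\psi)$ has the same order as $\|\theta(e)\|^2$. So (A3) compares the influences of blocks on characters. We now extend this to Boolean functions.

**Lemma 4.1** (Comparison Lemma). *For every $\varepsilon_0>0$ there is $K_0=K_0(q,K,\varepsilon_0)$ such that, if $c$ is small enough, all $\alpha\in[1/4,1/2]$ and $h:\{0,1\}^{\mathcal V}\to\{0,1\}$ satisfy*
$$\frac1{D_r}\sum_e\operatorname{Inf}_e(h)\le\frac{K_0}D\sum_{e\in G}\operatorname{Inf}_e(h)+\varepsilon_0I(h)+\xi .$$

As in [4], we measure a few coordinates to make the rest locally almost independent. That gives additive errors, whereas we need errors proportional to $I(h)$. We therefore use it directly only at influential cells, and use a linear approximation elsewhere.

### 4.1 Measurements

Let $\chi$ be a real function of one coordinate with mean zero and variance one. The complex functions of that coordinate have the orthonormal bases
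$$\{1,\chi\},\qquad\{(1\pm\chi)/\sqrt2\},\qquad\{(1\pm\mathrm i\chi)/\sqrt2\}.$$
To *measure* a unit vector $\psi\in L^2(\mu)$, choose one of these bases uniformly and independently for each cell. Then choose an element $\bigotimes_vY_v$ of the product basis with probability $|\langle\psi,\bigotimes_vY_v\rangle|^2$.

Let $m_v=\alpha(1-\alpha)\operatorname{Inf}_v(\psi)$. This is the Fourier weight of $\psi$ on sets containing $v$, and equals $3\Pr[Y_v=\chi]$. We write $\operatorname{MI}$ for mutual information and $H$ for binary entropy, and use three standard facts.

**(M1)** Given $R\subseteq\mathcal V$ and $Y_R$, let $\psi'$ be the normalised partial inner product of $\psi$ with $\bigotimes_{v\in R}Y_v$. The remaining $Y_v$ form a measurement of $\psi'$. Moreover, $\mathbb E\langle A\psi',\psi'\rangle=\langle A\psi,\psi\rangle$ for every operator $A$ on the coordinates outside $R$.

**(M2)** The six projections span the $2\times2$ matrices. So each operator $A$ on one coordinate has a function $g_A$, bounded by $O(1)$ times its norm, such that $\langle(\bigotimes_{v\in T}A_v)\psi,\psi\rangle=\mathbb E\prod_{v\in T}g_{A_v}(Y_v)$.

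**(M3)** Holevo's bound [27] says that the mutual information between a random state and the outcome of measuring it is at most the entropy of the averaged state. With (M1) for $R=\mathcal V-v$, this gives $\operatorname{MI}(Y_v;Y_{\mathcal V-v})\le H(m_v)$.

### 4.2 Proof of Lemma 4.1

It suffices to treat the unit vector $\psi=1-2h$. Put $m=\sum_vm_v$ and $w_e=1_{e\in G}/D+1/D_r$. The total weight is at most $2$ at each cell and at most $2\lambda$ at each pair of cells. Let $\sigma$ be small in terms of $q,K,\varepsilon_0$, and let $c\ll\sigma$.

Choose $t\in[\sigma,2\sigma]$ uniformly, and let $R$ contain each cell independently with probability $t$. Reveal $Y_R$, and let $\psi'$ be as in (M1). Primes indicate quantities computed for $\psi'$. Independently, choose $\eta$ uniformly from $\{\sigma^j:1\le j\le\lceil1/\sigma\rceil\}$.

A cell $v\notin R$ is *high* if $m_v'>\eta$, and *low* otherwise. A block is *cut* if it has a cell in $R$. An uncut block is *high* if it has a high cell, and *low* otherwise. We call a non-negative random variable *small* if its mean is $O(\sigma m+\xi^{3/2})$, with a constant independent of $\sigma$.

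**Step 1: error terms.** For uncut $e$, let $\kappa_e$ be the relative entropy of the law of $Y_{\partial e}$ given $Y_R$ with respect to the product of its marginals. Put
$$J_t(u,v)=\mathbb E_R\operatorname{MI}(Y_u;Y_v\mid Y_{R\setminus\{u,v\}}).$$
By the chain rule, the mean of $\kappa_e$ given $R$ is a sum of terms $\operatorname{MI}(Y_u;Y_v\mid Y_{R\cup T})$. There is one for each pair $u,v\in\partial e$, with $T\subseteq\partial e\setminus\{u,v\}$. Any given trace of $R$ on $\partial e\setminus\{u,v\}$ has probability at least $\sigma^k$. So each term, restricted to the event that $e$ is uncut, has mean at most $\sigma^{-k}J_t(u,v)$.

Also $\sum_{u\ne v}J_t(u,v)=\frac d{dt}\mathbb E_R\operatorname{MI}(Y_v;Y_{R-v})$, whose integral is at most $H(m_v)$ by (M3). Since $\sum_vH(m_v)\lesssim m\log n+\xi^2$,
$$\mathbb E\sum_{e\text{ uncut}}w_e\kappa_e\lesssim\lambda\sigma^{-k-1}\sum_vH(m_v)\lesssim\sigma^{-k-1}(cm+\xi^2).$$
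Thus $(\sigma\eta)^{-1}\sum w_e\kappa_e$ is small. The high blocks have total weight at most $2m'/\eta$, and $\sqrt\kappa\le\sigma\eta+\kappa/(\sigma\eta)$. Hence $\sum_{e\text{ high}}w_e\sqrt{\kappa_e}$ is small too.

Call a pair $(e,v)$ with $v\in\partial e\setminus R$ *exceptional* if $e$ is cut, or if $e$ is high and $v$ is low. The sum of $w_em_v'$ over exceptional pairs is small, for the following reasons.

- A block is cut with probability $O(\sigma)$, and $m_v'$ has mean $m_v$ given $R$.
- The intervals $(\sigma\eta,\eta]$ are disjoint for different $\eta$. So cells with $m'_v\in(\sigma\eta,\eta]$ contribute $O(\sigma m)$ in expectation.
- Cells with $m'_v\le\sigma\eta$ contribute $O(\sigma\eta\cdot m'/\eta)$ in high blocks.

**Step 2: low blocks.** Put $a_v=\nabla_v\psi'$ for low $v$, and $a_v=0$ otherwise. Let $e$ be low. The operator $\nabla_{\partial e}-\sum_{v\in\partial e}\nabla_v$ is bounded, and kills every Fourier character meeting $\partial e$ at most once. The Fourier weight of $\psi'$ on sets containing $u$ and $v$ is $9\Pr[Y_u=Y_v=\chi\mid Y_R]$. As squared Hellinger distance is at most relative entropy, this is $O(m_u'm_v'+\kappa_e)$. Therefore
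$$\|\nabla_{\partial e}\psi'-a(e)\|_2^2\lesssim\eta\sum_{v\in\partial e}m_v'+\kappa_e .$$

Letting $\theta\to0$ in (A3) gives $D_r^{-1}\sum_e|a(e)|^2\le KD^{-1}\sum_{e\in G}|a(e)|^2$ for real $a$. The same then holds for $a$ with values in a Hilbert space. Cut and high blocks contribute to the right side only through exceptional pairs. So
$$\frac1{D_r}\sum_{e\text{ low}}\operatorname{Inf}'_e\lesssim\frac1D\sum_{e\in G\text{ low}}\operatorname{Inf}'_e+\text{small}. \tag{4}$$

**Step 3: high blocks.** For high $v$, put
$$p^1_v=\|\psi'(\cdot\cup v)\|_2^2,\qquad p^0_v=\|\psi'(\cdot\setminus v)\|_2^2,\qquad\omega_v=\langle\psi'(\cdot\cup v),\psi'(\cdot\setminus v)\rangle,$$
and $b_v=|p^1_v-p^0_v|$. Since $\alpha p^1_v+(1-\alpha)p^0_v=1$, both $p^i_v$ are within $b_v$ of one, and $|\omega_v|\le1+b_v$. Choose independent random $\theta_v\in\mathbb R/\mathbb Z$ with $|\mathbb E\exp(2\pi\mathrm i\theta_v)-\omega_v|\le b_v$. Put $\theta_v=0$ at all other cells.

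Let $T$ be the set of high cells of a high block $e$. Expanding the square in $\operatorname{Inf}'_T$ gives expectations of product operators. By (M2) and Pinsker's inequality,
$$\begin{aligned}\operatorname{Inf}'_T&=\prod_Tp^1_v+\prod_Tp^0_v-2\operatorname{Re}\prod_T\omega_v+O(\sqrt{\kappa_e})\\&=\mathbb E_\theta|1-\exp(2\pi\mathrm i\theta(e))|^2+O\Big(\sqrt{\kappa_e}+\sum_Tb_v\Big).\end{aligned}$$
By (2), $\operatorname{Inf}'_T$ and $\operatorname{Inf}'_e$ are comparable up to the contribution of exceptional pairs. Low blocks have $\theta(e)=0$. Cut blocks have $\mathbb E_\theta\|\theta(e)\|^2\lesssim\sum(m'_v+b_v)$, summed over their high cells. Applying (A3) to $\theta$ gives
$$\frac1{D_r}\sum_{e\text{ high}}\operatorname{Inf}'_e\lesssim\frac1D\sum_{e\in G\text{ high}}\operatorname{Inf}'_e+\sum_{v\text{ high}}b_v+\text{small}. \tag{5}$$

**Step 4: the biases $b_v$.** For $v\notin R$, let $G_v$ be the set of uncut blocks of $G$ containing $v$. Sample $Z$ from $|\psi'|^2\mu$. As $|\psi|=1$, (M1) shows that $Z$ has law $\mu$ outside $R$ when we average over $Y_R$. By Lemma 2.7, the following hold except with probability $O(\xi^3)$:

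- $|G_v|\ge D/(2K)$;
- the proportion of $e\in G_v$ with $\partial e-v\subseteq Z$ is $\alpha^{k-1}\pm\sigma\eta$;
- the proportion with $(\partial e-v)\cap Z=\varnothing$ is $(1-\alpha)^{k-1}\pm\sigma\eta$.

Let $\tau_v$ be the probability of failure given $R,Y_R,\eta$. The quantity $\|\psi'(\cdot\cup\partial e)\|_2^2$ is $\alpha^{-k}$ times the conditional probability that $\partial e\subseteq Z$. So its average over $G_v$ is $p^1_v+O(\sigma\eta+\tau_v)$. Likewise, $\|\psi'(\cdot\setminus\partial e)\|_2^2$ has average $p^0_v+O(\sigma\eta+\tau_v)$. For each $e$, the two squared norms differ by $O(\sqrt{\operatorname{Inf}'_e})$. Hence
$$b_v\lesssim\sigma\eta+\tau_v+\frac1{\sigma\eta D}\sum_{e\in G_v}\operatorname{Inf}'_e .$$
There are at most $m'/\eta$ high cells, so the first two terms have a small sum.

Insert this in (5), add (4), and take expectations using (M1). By (2), cut blocks account for $O(\sigma m)$ of $D_r^{-1}\sum_e\operatorname{Inf}_e(\psi)$. We obtain
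$$\frac1{D_r}\sum_e\operatorname{Inf}_e(\psi)\lesssim\frac{\sigma^{-2-1/\sigma}}D\sum_{e\in G}\operatorname{Inf}_e(\psi)+\sigma m+\xi^{3/2}.$$
As $m\le I(h)$, the lemma follows for small $\sigma$. ∎

## 5 The absorbing method with an external absorber

We set up two absorbers, one for each half of the final partition. Their blocks need not belong to $G$.

**Lemma 5.1.** *There are disjoint $r$-graphs $X_j,X_j',A_j$ and families of blocks $\mathcal F_j$, for $j=1,2$, such that the following hold with $S_j=X_j\cup X_j'\cup A_j$, $S=S_1\cup S_2$ and $V=\mathcal V\setminus S$.*

**(B1)** *$\Delta(S)\le\beta n$, and every cell lies in $O(\beta)D$ blocks of $G$ that have another cell in $S$.*

**(B2)** *For each $X\in\{X_1,X_1',X_2,X_2'\}$, every $v\in V$ lies in at least $\beta'D$ blocks $e\in G$ with $\partial e-v\subseteq X$. Here $\beta'>0$ depends only on $q,K,\beta$.*

**(B3)** *$A_j$ and $\mathcal F_j$ are as in Theorem 2.4 for $X_j\cup X_j'$.*

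**(B4)** *There are weights $1/(2KD)\le x_e\le2K/D$ on $G[V]$ with $\sum_{e\supseteq v}x_e=1$ for all $v\in V$.*

*Proof.* Put each cell independently into each of the four disjoint sets $X_j,X_j'$ with probability $\beta/(20C_0)$, where we may assume $C_0\ge1$. W.h.p. Theorem 2.4 can be applied twice, each time avoiding the other sets, and gives (B3) with $\Delta(S)\le\beta n$. Now apply a uniformly random permutation of $[n]$ to everything. This does not change the law of the four sets. So w.h.p. Lemmas 2.6 and 2.7 give (B1) and (B2).

Apply (1) to $\varphi$ supported on $V$. By (B1), blocks outside $G[V]$ contribute $O(\beta)\sum|\varphi_v|$ to the right side. Hence $b_v=1-\deg_{G[V]}(v)/(2KD)$ satisfies
$$\sum_{v\in V}\varphi_vb_v\le\frac KD\sum_{e\in G[V]}\varphi(e)_+\qquad\text{for all }\varphi\in\mathbb R^V.$$
By separation, $b$ is represented by weights in $[0,K/D]$ on $G[V]$. Add $1/(2KD)$ to each weight. ∎

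Fix $j$, and use Section 3 with $z_0=S_j$, writing $\mathcal Z_j$ and $\nu_\alpha$. For $\mathcal R\subseteq\mathcal F_j$, let $f_{\mathcal R}(Z)=1$ if blocks of $G\cup(\mathcal F_j\setminus\mathcal R)$ decompose $Z\cup S_j$, and $f_{\mathcal R}(Z)=0$ otherwise.

Let $\mathcal R$ contain each member of $\mathcal F_j$ independently with probability $s$. With $\Phi$ from Lemma 3.3, define
$$F(\alpha,s)=\mathbb E_{\mathcal R}\,\nu_\alpha(f_{\mathcal R}=1),\qquad\bar I(\alpha,s)=\mathbb E_{\mathcal R}\mathbb E_\Phi I(f_{\mathcal R}\circ\Phi).$$

### 5.1 The starting point

**Lemma 5.2.** *$F(1/4,0)=1-o(1)$.*

*Proof.* Let $\alpha=1/4$ and $Z\sim\nu_\alpha$. By Lemma 3.2, w.h.p. for every $v\in V$, the blocks $e\supseteq v$ of $G[V]$ with $\partial e-v\subseteq Z$ have total $x$-weight $(1\pm\varepsilon)\alpha^{k-1}$. Rescaling gives weights on $G[Z]$ with degrees in $[1-2\varepsilon,1]$.

Spread the deficit of each $v\in Z$ evenly over its blocks into $X_j$ from (B2). Each receives weight at most $2\varepsilon/(\beta'D)\le1/D$. We obtain a weighted $k$-graph on the cells $Z\cup X_j$, with degree one on $Z$ and at most one on $X_j$. For a second weighted $k$-graph, give weight $1/D$ to each block of $G$ with one cell in $Z$ and the others in $X_j'$. All weighted codegrees are $O(\lambda)$.

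Replace each block by an independent Poisson number of copies, with mean $\log^4n$ times its weight. By Chernoff's inequality, w.h.p. the resulting multi-hypergraphs satisfy Theorem 2.5 with $D'=\log^4n+\log^3n$ and $a=1/5$. So blocks of $G$ decompose $Z$ together with part of $X_j\cup X'_j$.

Both $Z+S_j$ and $A_j$ lie in $\Lambda$, so the unused part of $X_j\cup X_j'$ is $q$-divisible. By (B3), $\mathcal F_j$ decomposes its union with $A_j$. ∎

### 5.2 Raising the density

**Lemma 5.3.** *For $\alpha\in[1/4,1/2]$ and all $s$, we have $\partial F/\partial\alpha\ge\Omega(\bar I)-O(\xi)$.*

*Proof.* Fix $\mathcal R$, and put $f=f_{\mathcal R}$, $h=f\circ\Phi$ and $I=\mathbb EI(h)$. We have
$$\frac d{d\alpha}\nu_\alpha(f=1)=\sum_{v\in V}\frac{\operatorname{Cov}_\nu(f,Z_v)}{\alpha(1-\alpha)} .$$
By (E1), (E3) and Lemma 3.1, the mean of $\nabla_vh$ over $\Phi$ and $Z$ is $\Pr[v\notin B]=1-o(1)$ times the summand at $v$, up to a negligible error. Hence
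$$\frac d{d\alpha}\nu_\alpha(f=1)=\sum_v\mathbb E\nabla_vh+o(I)+O(\xi). \tag{6}$$

The law of $B$ is invariant. So by Lemma 2.6, except with probability $2\xi^2$, every cell lies in at most $2\varepsilon D$ blocks of $G$ with another cell in $B$. Fix such a $B$ and a defined $\Phi$, and put $G'=G[V\setminus B]$.

Adding a block of $G$ preserves decomposability. By (E1) and (E2), $\nabla_{\partial e}h\in\{0,1\}$ for $e\in G'$, so $\operatorname{Inf}_e(h)=\mathbb E_\mu\nabla_{\partial e}h$. Order the cells of $e$ and switch them on one at a time. This gives
$$\mathbb E_\mu\nabla_{\partial e}h=\sum_{v\in\partial e}\mathbb E_\mu[\omega_{e,v}\nabla_vh],$$
where $\omega_{e,v}$ is the indicator of a fixed pattern on $\partial e-v$, divided by its probability.

For $v\in V\setminus B$, the function $\sum_{e\in G',\,e\supseteq v}x_e\omega_{e,v}$ is bounded and has mean $1-O(\varepsilon)$ by (B4). By Lemma 2.7, it equals $1+O(\varepsilon)$ outside a set of measure $\xi^3$. Therefore
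$$\sum_{e\in G'}x_e\operatorname{Inf}_e(h)=\sum_v\mathbb E_\mu\nabla_vh+O(\varepsilon I(h)+\xi). \tag{7}$$

The function $h$ depends only on $V\setminus B$. So (2) and (B1) give $D^{-1}\sum_{e\in G\setminus G'}\operatorname{Inf}_e(h)\lesssim\beta I(h)$. As $x_e\gtrsim1/D$, combining (6) and (7) yields
$$\frac1D\sum_{e\in G}\mathbb E\operatorname{Inf}_e(h)\le O(1)\frac d{d\alpha}\nu_\alpha(f=1)+O(\beta I+\xi).$$

By (E5) and Lemma 4.1, with $\varepsilon_0$ small compared with the constant in (E5), the left side is at least $\Omega(I)-O(\xi)$. The constants do not depend on $\beta$, so the term $O(\beta I)$ can be absorbed. Now average over $\mathcal R$. ∎

### 5.3 Deleting the absorber

**Lemma 5.4.** *For $\alpha\in[1/4,1/2]$ and $s>0$, we have $-\partial F/\partial s\lesssim(\beta+\lambda/s)\bar I+\xi/s$.*

*Proof.* By the Margulis–Russo formula,
$$-\frac{\partial F}{\partial s}=\frac1s\,\mathbb E\sum_{b\in\mathcal R}\nu(f_{\mathcal R-b}>f_{\mathcal R}).$$
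We replace $b$ by blocks of $G$, chosen so that no cell is used too often.

For $u\in V$, let $\ell(u)$ count the triples $(b,w,e')$ with $b\in\mathcal R$, $w\in\partial b$, $e'\in G$ and $u\cup w\subseteq e'$. For $v\in S$, put
$$T_v=\sum_{e\in G,\ e\supseteq v}\ \sum_{u\in\partial e\cap V}\ell(u).$$
This is a weighted sum of the independent indicators $1_{b\in\mathcal R}$. By (B1) and (B3), its mean is $O(\beta sD^2)$. By (A1), the at most $C_0$ blocks $b\supseteq v$ have weight $O(\lambda D^2)$, and all others have weight $O(\lambda^2D^2)$. Since $\lambda\log n\le1$, Chernoff's inequality shows that, with probability at least $1-\xi^2$,
$$T_v\lesssim(\beta s+\lambda)D^2\qquad\text{for all }v\in S .$$

Fix such an $\mathcal R$. Call $u\in V$ *light* if $\ell(u)\le K'(\beta s+\lambda)D$, where $K'=O(1)$ is large. By the bound on $T_v$ and (B1), each $v\in S$ lies in at least $D/(2K)$ blocks of $G$ whose other cells are all light.

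For $b\in\mathcal R$, choose such a block $e_v$ uniformly for each $v\in\partial b$. By (A1), the sets $\partial e_v$ are pairwise disjoint with probability $1-O(\lambda)$, and we condition on this. Put $y_b=\bigcup_v(\partial e_v-v)$. Then $y_b\subseteq V$ and $y_b=\sum_v\partial e_v-\partial b\in\Lambda$. Moreover,
$$\Pr[u\in y_b]\lesssim\lambda,\qquad\sum_{b\in\mathcal R}\Pr[u\in y_b]\lesssim\beta s+\lambda\qquad\text{for all }u. \tag{8}$$

Suppose $f_{\mathcal R-b}(Z)=1$ and $f_{\mathcal R}(Z)=0$. Then the decomposition witnessing the first equality uses $b$. If $y_b\cap Z=\varnothing$, replacing $b$ by the blocks $e_v$ shows that $f_{\mathcal R}(Z\cup y_b)=1$. By Lemma 3.2, for all $Z$ outside a set of measure $\xi^3$, the set $y_b$ avoids $Z$ with probability $\Omega(1)$. So (E4) and (2) give
$$\nu(f_{\mathcal R-b}>f_{\mathcal R})\lesssim\sum_u\Pr[u\in y_b]\ \mathbb E\operatorname{Inf}_u(f_{\mathcal R}\circ\Phi)+\xi^3 .$$
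Sum over $b$ using (8), and average over $\mathcal R$. ∎

## 6 Degree conditions in dense and random hypergraphs

Here implicit constants depend on $q$ and $\gamma$. As in [10], we use the threshold $\delta_d$ through its definition alone. The two constructions in the next proof are forms of the local decoding and clique exchange tools of design theory [11, 16].

**Lemma 6.1.** *For every $\gamma>0$ there is $K_1$ such that, for large $n$, every $q$-graph $G^*$ on $[n]$ with $\delta_d(G^*)\ge(\delta_d+\gamma)D_d$ satisfies (A2) and (A3) with $D=D_r$ and $K=K_1$.*

*Proof.* Call a set of points *good* if $G^*$ contains a Steiner system on it. Let $m$ be a large admissible constant; every $m\equiv q\pmod{r!M}$ is admissible. Fix at most $r$ points, and extend them to a uniformly random $m$-set. The relative degree of each of its $d$-subsets has mean at least $\delta_d+\gamma-O(1/m)$, and each random point affects it by $O(1/m)$. By Azuma's inequality and a union bound,
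$$\text{the extension is good with probability }1-e^{-\Omega(m)}. \tag{9}$$

*Condition (A2).* Put $\eta=(m+r)^{-2r}/3$. Call an $(m+r)$-set *great* if all its $m$-subsets are good. By (9), the proportion $\pi_v$ of great sets among the $(m+r)$-sets containing a cell $v$ is at least $1-\eta$.

In an $(m+r)$-set, the inclusion matrix between cells and $m$-subsets is the adjacency matrix of a Kneser graph. Its eigenvalues are $\pm\binom{m-i}{r-i}$ for $0\le i\le r$, so its inverse has norm at most one. Constant weights $1/\binom mr$ represent the all-ones vector. Hence every vector with entries in $[1-3\eta,1+3\eta]$ is represented by weights in $[0,2]$.

Given $b$ with entries in $[1-\eta,1+\eta]$, represent $(b_v/\pi_v)_v$ in every great set. Add these representations and divide by $\binom{n-r}m$. Then replace each good $m$-set by a Steiner system on it. This represents $b$ with weights $O(1/D_r)$ on $G^*$.

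*Condition (A3).* Let $J=\mathbb E[1_{e\in G^*}\|\theta(e)\|^2]$ for a uniform block $e$. Choose a prime $p_0\in[m,2m]$ and distinct $x_1,\dots,x_m\in\mathbb F_{p_0}$. For a polynomial $g$, put $U_g=\{(x_i,g(x_i)):i\le m\}$. The families $\{U_g:\deg g<r\}$ and $\{U_{g+x^r}:\deg g<r\}$ cover the same cells, each exactly once. So $\partial U_0$ is a signed sum of $\partial U'$ over fewer than $2(2m)^r$ other $m$-sets $U'$, each meeting $U_0$ in at most $r$ points.

Map $U_0$ to a given $m$-set $U$, and the other points at random. By (9), all the $U'$ are good with probability at least $1/2$. In that case $\|\theta(U)\|^2\lesssim\sum_{U'}\sum_{e\subseteq U',\,e\in G^*}\|\theta(e)\|^2$. Averaging over $U$ gives
$$\mathbb E_{|U|=m}\|\theta(U)\|^2\lesssim J. \tag{10}$$

Fix one such $m=m_1$, and let $M_1=\prod_{i<r}\binom{m_1-i}{r-i}$. Choose $m_2>m_1$ with $m_2\equiv q\pmod{r!M_1^2}$. Then $\binom{m_2-i}{r-i}=h_i\binom{q-i}{r-i}$ with $h_i\equiv1\pmod{M_1}$. Put $h=\prod_{i<r}h_i$. For a block $e$, the vector $h\,\partial e$ is $m_2$-divisible and $(h-1)\partial e$ is $m_1$-divisible.

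By Theorem 2.1, $\partial e$ is a bounded integer combination of vectors $\partial U$ with $|U|\in\{m_1,m_2\}$. Apply a random permutation to this identity, and use (10) for $m_1$ and $m_2$. This gives $\mathbb E_e\|\theta(e)\|^2\lesssim J$, as required. ∎

The same argument with $m=q$ applies to any nearly complete $G^*$. With Theorem 1.1, this shows that $\delta_d<1$.

We now pass to random hypergraphs. A *test* is a vector $a$ on blocks of one of two forms, where $\varphi\in\mathbb R^{\mathcal V}$:

- $a_e=\varphi(e)_+$, of *cost* $w=\sum_v|\varphi_v|$;
- $a_e=\|\varphi(e)\|^2$, of *cost* $w=\sum_v\varphi_v^2$.

**Lemma 6.2.** *Let $\delta_d+\gamma\le1$ and $0<\varepsilon\le\gamma/2$, and let $p\ge C\log n/n^{q-d}$ with $C$ large. W.h.p. $\mathcal H=\mathcal H^q(n,p)$ has the following property. For every $G\subseteq\mathcal H$ with $\delta_d(G)\ge(\delta_d+\gamma)pD_d$ and every test $a$ of cost $w$, there is $G^*$ with $\delta_d(G^*)\ge(\delta_d+\gamma/4)D_d$ and*
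$$\frac\gamma4\sum_{e\in G^*}a_e\le\frac1p\sum_{e\in G}a_e+\varepsilon D_rw .$$

*Proof.* For $\tau:\binom{[n]}d\to\mathbb R_{\ge0}$, write $\tau(e)=\sum_{T\subseteq e}\tau_T$ and $|\tau|=\sum_T\tau_T$. We first show that w.h.p., for all $\tau$ and all tests,
$$\sum_{e\in\mathcal H}(\tau(e)-a_e)_+\le p\sum_e(\tau(e)-a_e)_++\varepsilon p(D_d|\tau|+D_rw). \tag{11}$$

Let $\varepsilon'\ll\zeta\ll\varepsilon$. Colour the $d$-sets and, separately, the cells with boundedly many colours. Suppose $s_d$ and $s_r$ of them have a non-zero colour. Let $g(e)\in[0,1]$ be determined from the colours inside $e$ by one of boundedly many rules, and vanish if these colours are all zero. By Chernoff's inequality,
$$\sum_{e\in\mathcal H}g(e)\le p\sum_eg(e)+\varepsilon'p(D_ds_d+D_rs_r) \tag{12}$$
fails with probability $n^{-\Omega(\varepsilon'^2C(s_d+s_r))}$. There are at most $n^{2q(s_d+s_r)}$ colourings, so w.h.p. (12) always holds. Also, w.h.p. all $d$-degrees and $r$-degrees are at most twice their means.

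Let a $d$-set have *size* $\tau_T$, and a cell have size $|\varphi_v|$ or $\varphi_v^2$, according to the type of test. A block has *level* $j\in\mathbb Z$ if the largest size inside it lies in $[2^j,2^{j+1})$.

At level $j$, round all values towards zero to multiples of $\zeta2^j$, except that for the second type we round $\varphi$ to multiples of $\zeta2^{j/2}$. Then round the resulting value of $(\tau(e)-a_e)_+$ to a multiple of $\zeta2^j$. This changes it by $O(\zeta2^j)$. Colour each set of size below $2^{j+1}$ by its rounded value and by whether its size reaches $2^j$. Give all larger sets one further colour. The rounded contribution of level $j$ is then $O(2^j)$ times a function $g$ as in (12), and only sets of size at least $\zeta^22^j$ have a non-zero colour.

Summing over $j$, the errors from (12) total $O(\varepsilon'\zeta^{-2})p(D_d|\tau|+D_rw)$. By the degree bounds, the rounding errors total $O(\zeta)p(D_d|\tau|+D_rw)$. This proves (11).

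Now minimise $\sum_eg_ea_e$ over $g\in[0,1]^{\binom{[n]}q}$ with all weighted $d$-degrees at least $(\delta_d+\gamma/2)D_d$. By linear programming duality, the minimum equals
$$(\delta_d+\gamma/2)D_d|\tau|-\sum_e(\tau(e)-a_e)_+$$
for some $\tau\ge0$. On the other hand, the degree condition on $G$ gives
$$\sum_{e\in G}a_e\ge(\delta_d+\gamma)pD_d|\tau|-\sum_{e\in\mathcal H}(\tau(e)-a_e)_+ .$$
By (11), an optimal $g$ satisfies $\sum_eg_ea_e\le p^{-1}\sum_{e\in G}a_e+\varepsilon D_rw$. Take $G^*=\{e:g_e\ge\gamma/4\}$. ∎

## 7 Putting everything together: proofs of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Take the sets from Lemma 5.1, fix $j$, and put $s_0=n^{-r-1}$. Since $|\mathcal F_j|=O(N)$, w.h.p. $\mathcal R=\varnothing$ when $s=s_0$. So $F(1/4,s_0)=1-o(1)$ by Lemma 5.2.

For a large constant $K_2=K_2(q,K)$, define
$$\alpha(s)=\frac14+K_2\int_{s_0}^s\Big(\beta+\frac\lambda t\Big)\,dt .$$
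Then $\alpha(1)\le1/4+K_2(\beta+(r+1)c)<1/2$. By Lemmas 5.3 and 5.4, the gain along this path outweighs the loss:
$$\frac d{ds}F(\alpha(s),s)\ge-O(\xi/s).$$
Hence $F(\alpha(1),1)=1-o(1)$. One more application of Lemma 5.3 gives $F(1/2,1)=1-o(1)$.

At $s=1$ all auxiliary blocks have been deleted, and $\nu_{1/2}$ is uniform. So for $j=1,2$, almost all $Z\in\mathcal Z_j$ are such that blocks of $G$ decompose $Z\cup S_j$. As $n$ is admissible, $\mathcal V\in\Lambda$, and thus $Z\mapsto V\setminus Z$ is a bijection from $\mathcal Z_1$ to $\mathcal Z_2$. Choose $Z$ for which both $Z\cup S_1$ and $(V\setminus Z)\cup S_2$ are decomposable in $G$. These two sets partition $\mathcal V$, so the union of the decompositions is a Steiner system. ∎

*Proof of Theorem 1.2.* If $\delta_d+\gamma>1$, then w.h.p. no subgraph meets the degree condition, so assume otherwise. Put $D=2pD_r$. Take $K_1$ from Lemma 6.1 for $\gamma/4$. Choose $\varepsilon$ small and $K$ large in terms of $q,\gamma,K_1$. Then take $c$ from Theorem 1.1, and finally $C$ large.

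*Condition (A1).* W.h.p. all cells have degree at most $D$ in $\mathcal H=\mathcal H^q(n,p)$. If $D\ge\log^4n$, then w.h.p. all $(r+1)$-degrees are $O(\log n+D/n)\le\lambda^2D/k$, which suffices.

If $D<\log^4n$, a first moment calculation shows that w.h.p. all $(r+1)$-degrees are at most $r+1$. For fixed $v\ne w$, the expected number of triples $(e,u,e')$ as in (A1) is $O(D^2/n)$. So w.h.p. no pair $v,w$ has $2r+1$ such triples with no block in common. Each block occurs in $O(1)$ triples for that pair, so there are $O(1)$ triples in all. Since $\lambda D=\Omega(cC)$, (A1) holds for $\mathcal H$ and all its subgraphs.

Now let $G$ be as in the theorem, and assume the conclusion of Lemma 6.2.

*Condition (A2).* Given $\varphi$, apply Lemma 6.2 to $a_e=\varphi(e)_+$. By Lemma 6.1, the resulting $G^*$ satisfies (1) with $D_r$ and $K_1$. Therefore
$$\sum_v\varphi_v+\frac1{K_1}\sum_v|\varphi_v|\le\frac{4K_1}\gamma\Big(\frac2D\sum_{e\in G}\varphi(e)_++\varepsilon\sum_v|\varphi_v|\Big).$$
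By the choice of $\varepsilon$ and $K$, this is (1) for $G$.

*Condition (A3).* Given $\theta$, average Lemma 2.2(ii) over $W$. This gives a real $\varphi$ with $\varphi(e)\equiv\theta(e)$ for all blocks and $D_r\sum_v\varphi_v^2\lesssim\sum_e\|\theta(e)\|^2$. Apply Lemma 6.2 to $a_e=\|\varphi(e)\|^2$, and Lemma 6.1 to the resulting $G^*$. We get
$$\sum_e\|\theta(e)\|^2\lesssim\frac1p\sum_{e\in G}\|\theta(e)\|^2+\varepsilon\sum_e\|\theta(e)\|^2 ,$$
which gives (A3). Theorem 1.1 now applies to $G$. ∎
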